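\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\Gr{\mathrm{Gr}}
\def\SW{\mathrm{SW}}
\def\lk{\mathrm{lk}}
\def\sgn{\mathrm{sgn}}
\def\ind{\mathrm{ind}}
\def\eps{\varepsilon}

\title{Linked tori and non-K\"ahler copies of surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a Horikawa surface on the Noether line, or a complete intersection surface of general type. We construct infinitely many symplectic 4-manifolds $X[n]$ with the homeomorphism type, canonical class and Seiberg--Witten invariants of $X$. No two of them are deformation equivalent, and none is deformation equivalent to a K\"ahler surface. The construction applies to a large class of symplectic sums along curves of genus at least two, including fiber sums of hyperelliptic Lefschetz fibrations. The manifolds $X[n]$ contain pseudoholomorphic tori which cancel in every Gromov invariant, but which cannot be removed because they link one another.
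\end{abstract}
\maketitle

\section{Introduction}

This paper grows out of the question with which Terry Fuller closes \cite{Fuller}. There he finds infinite families of Lefschetz pencils on the fiber sums of two hyperelliptic genus $h$ fibrations $Z_h$ and $H_h$, and proposes them as a tool for comparing the Horikawa surfaces $H_2(2\ell)$ and $Y_2(\ell)$. For odd $\ell\geq 3$ these surfaces are homeomorphic and have the same Seiberg--Witten invariants, so they were long a test case for finer symplectic invariants \cite{Auroux}. Anar Akhmedov and Ludmil Katzarkov have now shown that the two are diffeomorphic \cite{AK}, and, together with Denis Auroux, that they are symplectomorphic \cite{AAK}. The question behind the test case remains. Among symplectic 4-manifolds, is a simply connected surface of general type determined up to deformation by its homeomorphism type and its Seiberg--Witten invariants? We show that the answer is no for every Horikawa surface on the Noether line, and for many other classical surfaces.

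Ronald Fintushel and Ronald Stern found nondiffeomorphic symplectic 4-manifolds with equal Seiberg--Witten invariants by passing to finite covers \cite{FS1}. Their later simply connected families \cite{FS2} were offered as candidates, without a way to tell the members apart. Curtis McMullen and Clifford Taubes distinguished symplectic forms on a simply connected manifold by the position of the canonical class among the basic classes \cite{MT}. Neither covers nor basic classes help for a simply connected manifold whose only basic classes are $\pm K$. To my knowledge, no example of the kind constructed here was known for a simply connected surface of general type.

In Section~\ref{sec:sums} we describe the symplectic sums $X$ to which our method applies, and define a deformation invariant from the linking of pseudoholomorphic tori. In Section~\ref{sec:manifolds} we alter the neck of $X$ by $6n$ Luttinger surgeries to obtain a manifold $X[n]$. The main result, Theorem~\ref{thm:main}, is in Section~\ref{sec:theorem}. It says that $X[n]$ has the homeomorphism type and Seiberg--Witten invariants of $X$, that its deformation class determines $n$, and that for $n\geq1$ this class contains no K\"ahler form. The last section discusses what is left open. In particular, we do not decide whether $X[n]$ is diffeomorphic to $X$.

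Several ideas come from earlier work. The correspondence between periodic orbits of a surface map and holomorphic tori is due to Ionel and Parker \cite{IP}; see also \cite{Hutchings}. Spano \cite{Spano} refines these counts by twisting them. Our surgeries are modeled on the null moves of Garoufalidis and Rozansky \cite{GR}, which preserve the Alexander polynomial of a knot while changing its two-loop invariant. The idea of detecting such a move with closed orbits was suggested by Watanabe's description of two-loop invariants through flow lines \cite{Watanabe}.

Background on pseudoholomorphic curves can be found in \cite{MS}. The \emph{deformation class} of a symplectic form is its path component among all symplectic forms. Two manifolds are \emph{deformation equivalent} if a diffeomorphism matches their deformation classes. We write $K$ for the canonical class, identify $H^2$ with $H_2$, and denote the right-handed Dehn twist about a curve $d$ by $D_d$.

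\section{Symplectic sums and holomorphic tori}\label{sec:sums}

\subsection{Sums of K\"ahler surfaces}\label{sec:kahler}

Let $(V_1,\omega_1)$ and $(V_2,\omega_2)$ be simply connected compact K\"ahler surfaces. Suppose they contain smooth connected complex curves of the same genus $h\geq2$ and of opposite self-intersection. After scaling, identify both curves with a surface $\Sigma$ with area form $\beta$. Assume that $V_2\setminus\Sigma$ is simply connected. We call the symplectic sum \cite{Gompf,MW}
$$X=(V_1\setminus\Sigma)\cup P\cup(V_2\setminus\Sigma)$$
a \emph{K\"ahler sum}. Here $P$ is a circle bundle over $\Sigma$. The manifold $X$ is simply connected. Its form $\omega_0$ restricts to $\omega_i$ on $V_i\setminus\Sigma$, and on a neck $P\times[-\delta,\delta]$ it is
\begin{equation}\label{eq:neck}
\omega_0=\kappa\wedge dt+\beta-t\,d\kappa .
\end{equation}
The connection form $\kappa$ can be chosen freely. We take $P$ to be trivialized, with $\kappa=d\theta$, outside a small disk in $\Sigma$.

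The preimage in $P$ of a loop in $\Sigma$ is a \emph{rim torus}. Let $R\subset H_2(X;\Z)$ be the lattice spanned by these tori. Every loop in $\Sigma$ has a lift to $P$ which bounds in $V_1\setminus\Sigma$, and all its lifts bound in $V_2\setminus\Sigma$. The resulting closed surfaces are dual to the rim tori. Thus $R$ is a primitive isotropic sublattice, isomorphic to $H_1(\Sigma;\Z)$, and $b^+(X)>1$. The form $\omega_0$ vanishes on $R$ and is positive on a section of $P$, if there is one. It follows that $H_2(P;\R)\to H_2(X;\R)$ is injective.

A real class $A\in R^\perp$ is represented by a cycle meeting $P$ in fibers. Collapsing them gives classes $A_i\in H_2(V_i;\R)$ with
$$A_1\cdot\Sigma=A_2\cdot\Sigma,\qquad \omega_0(A)=\omega_1(A_1)+\omega_2(A_2).$$
This identifies $R^\perp/R$, over $\R$ and with its intersection form, with $w^\perp/\R w$, where $w$ is the isotropic vector $(\Sigma,-\Sigma)$ in $H_2(V_1;\R)\oplus H_2(V_2;\R)$. Let
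$$\Lambda\subset R^\perp/R$$
be the subspace on which both $A_i$ have type $(1,1)$. By the Hodge index theorem, $H^{1,1}(V_1)\oplus H^{1,1}(V_2)$ has two positive directions. Hence $\Lambda$ is nondegenerate and has exactly one.

\subsection{Gromov invariants}\label{sec:taubes}

We use the following theorems of Taubes \cite{Taubes1,Taubes2}. Let $W$ be a closed, simply connected, minimal symplectic 4-manifold with $b^+>1$. Then
$$\SW(K-2A)=\pm\Gr(A),\qquad \Gr(0)=1,\qquad \Gr(K-A)=\pm\Gr(A).$$
If $A\neq0$ and $\Gr(A)\neq0$, then $A^2=K\cdot A\geq0$, and $A$ has positive area for every form in the deformation class.

\subsection{Linking numbers of tori}

Let $W$ be any closed simply connected symplectic 4-manifold, and let $A\neq B$ be primitive classes with
\begin{equation}\label{eq:pair}
A^2=B^2=A\cdot B=K\cdot A=K\cdot B=0 .
\end{equation}
For generic compatible $J$, each class contains finitely many embedded $J$-holomorphic tori $T$, and each torus has a sign $\sgn(T)$. Suppose the signed count in class $A$ is zero. Then the cycle
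$$Z_A=\sum_{[T]=A}\sgn(T)\,T$$
bounds a 3-chain $Y$. A torus $T'$ in class $B$ is disjoint from $Z_A$, by positivity of intersections. So $Y\cap T'$ defines a class in $H_1(T';\Z)$, which is independent of $Y$ because $H_3(W;\Z)=0$. Let $\ell(T')\geq0$ be its divisibility, with $\ell(T')=0$ for the zero class. Define
$$L(A,B)=\sum_{[T']=B}\sgn(T')\,\ell(T').$$
If the signed count in class $A$ is not zero, set $L(A,B)=0$.

\begin{Prop}\label{prop:link}
The integer $L(A,B)$ depends only on the deformation class. It can be computed with any compatible $J$ for which all genus one stable maps in the classes $A$ and $B$ are regular embedded tori. If $L(A,B)\neq0$, then $A$ and $B$ are represented by $J$-holomorphic curves for every $J$ compatible with a form in the deformation class.
\end{Prop}

\begin{proof}
Take a generic path of compatible pairs $(\omega_s,J_s)$. A simple $J_s$-holomorphic curve of genus $k$ has index $2k-2+2c_1\geq-1$. Thus $c_1\geq1$ on spheres and $c_1\geq0$ on tori. It follows that no component of a genus one stable map with $c_1=0$ covers a nonconstant sphere. By stability, the domain of such a map is a smooth torus. If its class is $A$ or $B$, the map is simple because the class is primitive, and it is embedded by the adjunction formula. By Gromov compactness, the parametrized moduli spaces for $A$ and $B$ are compact oriented 1-manifolds. In particular, the signed count in class $A$ is invariant. Assume it is zero.

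The tori in class $A$ sweep out a 3-chain $\mathcal Z$ in $[0,1]\times W$. Together with the chains $Y_0$ and $Y_1$ at the two ends it forms a cycle, which bounds. A bounding 4-chain defines a class in $H^1(([0,1]\times W)\setminus\mathcal Z;\Z)$ whose restrictions to the ends are dual to $Y_0$ and $Y_1$. An arc in the moduli space for $B$ gives a map of $[0,1]\times T^2$ into the complement of $\mathcal Z$. Pulling back the class shows that $\ell$ has the same value at the two ends of the arc. Summing over the arcs proves invariance.

The other two statements follow by approximating $J$ by generic structures and using Gromov compactness.
\end{proof}

Let $\mu(W)$ be the least nonzero value of $|L(A,B)|$ over all such pairs, with $\mu(W)=\infty$ if there is none. This number is an invariant of deformation equivalence.

\section{The manifolds $X[n]$}\label{sec:manifolds}

Fix a K\"ahler sum $X$. We will replace the interval direction in its neck by a flow with closed orbits.

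\subsection{A map of an infinite cyclic cover}

Regard $\Sigma$ as the torus $\R^2/\Z^2$ with a small disk about the origin replaced by a surface $\Theta$ of genus $h-1$. Let $c\subset\Theta$ be a curve parallel to $\partial\Theta$, and let $u,v$ be simple closed curves on the inner side of $c$ which meet once. Collapsing $\Theta$ maps $\Sigma$ to the torus. Pulling back the universal cover gives a plane $\widetilde\Sigma$ with a copy $\Theta_p$ of $\Theta$ at each $p\in\Z^2$. The coordinates $x,y$ are constant on each copy.

Let $\Gamma_1\subset\widetilde\Sigma$ be the graph made of the following four pieces.
\begin{itemize}
\item The circle $c_1$ is the copy of $c$ in $\Theta_{(1,0)}$.
\item The curve $a_1$ is the band sum of $u\subset\Theta_{(1,1)}$ and $-u\subset\Theta_{(3,0)}$. The band drops vertically from $\Theta_{(1,1)}$ to the line $y=\frac12$, follows this line to the right, and descends to $\Theta_{(3,0)}$.
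\item The curve $b_1$ is the band sum of $v\subset\Theta_{(3,0)}$ and $-v\subset\Theta_{(5,0)}$. The band is disjoint from the previous one. It rises to $y=\frac12$, follows this line, and descends.
\item The arc $e_1$ runs from the outer side of $c_1$ to the lower strand of $a_1$ near $(\frac32,\frac12)$.
\end{itemize}
Within each copy of $\Theta$ that it enters, a band crosses $c$ once and otherwise avoids $u\cup v$. It can arrive on either side of $u$ or $v$, so the stated orientations can be arranged. The curves $a_1$ and $b_1$ meet once. We choose the arcs so that $\Gamma_1$ meets $\Gamma_1+(0,1)$ only at the two points where $a_1$ crosses $c_1+(0,1)$.

Define $\Gamma_2=c_2\cup a_2\cup b_2\cup e_2$ in the same way, after translating by $(1,10)$ and exchanging $u$ with $v$.

Let $\xi$ be the closed 1-form $20\,dx+dy$ on $\Sigma$. The function $z=t-\int\xi$ is a fibration $\Sigma\times\R\to\R/\Z$, with fiber
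$$F=z^{-1}(0)\cong\widetilde\Sigma/\Z(1,-20).$$
On $F$ the height is $t=20x+y$. The flow of $\partial_t$ has a return map $\tau\colon F\to F$, which is translation by $(0,1)$. It preserves the pullback of $\beta$.

The two graphs embed disjointly in $F$, and $\Gamma_j\cap\tau\Gamma_j$ still consists of the two points just described. The heights at which the curves visit copies of $\Theta$ are
\begin{equation}\label{eq:heights}
\begin{array}{lll}
c_1:\ 20,\qquad & a_1:\ 21,\ 60,\qquad & b_1:\ 60,\ 100,\\
c_2:\ 50, & a_2:\ 51,\ 90, & b_2:\ 90,\ 130.
\end{array}
\end{equation}

Let $S_j\subset F$ be a thin neighborhood of $\Gamma_j$. It has genus one and two boundary components. In its interior, take disjoint curves $d_j,d_j',d_j''$ as follows. The curve $d_j$ is parallel to the boundary component that follows $c_j$. The curve $d_j'$ is parallel to the other component, and $d_j''$ bounds a smaller neighborhood of $a_j\cup b_j$. Set
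$$f=\prod_{j=1,2}D_{d_j}\,D_{d_j''}\,D_{d_j'}^{-1},$$
using area-preserving twists supported in thin disjoint annuli.

\begin{Lem}\label{lem:f}
Let $\lambda$ be a properly embedded arc in $S_j$.
\begin{itemize}
\item[(a)] The map $H_1(S_j)\to H_1(\Sigma)$ is zero.
\item[(b)] The loop $f(\lambda)\lambda^{-1}$ is null-homologous in $S_j$. Consequently it lies in the normal closure of $c_j$ and $a_j$ in $\pi_1(S_j)$.
\item[(c)] If $\lambda$ is the cocore of an edge of $\Gamma_j$ other than $c_j$, then this loop lies in the normal closure of $c_j$.
\end{itemize}
\end{Lem}

\begin{proof}
The curves $a_j,b_j,c_j$ are null-homologous in $\Sigma$, which gives (a). For (b), the curve $d_j''$ is null-homologous in $S_j$, while $d_j$ and $d_j'$ are homologous. Also, killing $c_j$ and $a_j$ in $\pi_1(S_j)$ leaves an abelian group. For (c), cap off the boundary component parallel to $d_j$. The arc $\lambda$ has its ends on the other component. Now $d_j$ bounds a disk and $d_j'$ is parallel to $d_j''$, so $f$ becomes isotopic to the identity relative to the boundary.
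\end{proof}

For $n\geq0$, let $f_n$ be the product of the conjugates $\tau^{200k}f\tau^{-200k}$ for $0\leq k<n$. It is supported in neighborhoods of $2n$ disjoint graphs, which we number $\Gamma_1,\dots,\Gamma_{2n}$ by the heights of their circles $c_j$. Cut $\Sigma\times\R$ along $F$ and reglue, so that a flow line reaching $p\in F$ from below continues from $f_n(p)$. Call the result $C_n$.

The flow and the closed forms $dz$ and $\beta$ descend to $C_n$, and the return map is $\tau f_n$. Outside a compact set, $C_n$ agrees with $\Sigma\times\R$. The levels $t=200k$ separate the $n$ copies of the construction, and the flow crosses these levels upward. Each closed orbit therefore lies in one slab between consecutive levels.

\begin{Lem}\label{lem:C}
\begin{itemize}
\item[(a)] Each end of $C_n$ carries its homology isomorphically. Cycles in the complement of the $S_j$ have the same homology classes and linking numbers in $C_n$ as in $\Sigma\times\R$.
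\item[(b)] The two ends normally generate $\pi_1(C_n)$.
\end{itemize}
\end{Lem}

\begin{proof}
(a) In either manifold, a 1-cycle can be pushed off the $S_j$. A 2-chain in general position, with boundary off the $S_j$, meets $S_j$ in a relative cycle $\lambda$. Regluing creates the additional boundary $f(\lambda)-\lambda$, which bounds in $S_j$ by Lemma~\ref{lem:f}(b). The same argument works in reverse. This proves the statements about $H_1$ and linking numbers, and the statement about $H_2$ follows by duality.

(b) Let $Q$ be the quotient of $\pi_1(C_n)$ by the normal closure of the ends. It suffices to show that the meridian of every edge of every graph dies in $Q$, since $Q$ is then a quotient of $\pi_1(\Sigma\times\R)$. In $C_n$, the meridian of an edge with cocore $\lambda$ is homotopic to $f(\lambda)\lambda^{-1}$.

Push $c_j$ slightly inward in $\Theta$, and then straight down to the lower end. The annulus it sweeps out misses all the circles $c_i$. By \eqref{eq:heights}, it meets only edges of graphs $\Gamma_i$ with $i<j$. Induction on $j$, using Lemma~\ref{lem:f}(c), shows that each $c_j$ dies in $Q$. So do the meridians of all edges other than the circles.

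Now push $a_j$ straight up to the upper end, and perturb the annulus into general position. By \eqref{eq:heights}, the only circles it meets are $c_i$ with $i>j$. Downward induction, using Lemma~\ref{lem:f}(b), shows that each $a_j$ dies in $Q$, and with it the meridian of $c_j$.
\end{proof}

\subsection{Closed orbits}

Put $g=\tau f$. Closed orbits in $C_1$ correspond to periodic orbits of $g$, and have classes in $H_1(C_1)=H_1(\Sigma)$. The period of an orbit is the value of $dz$ on its class.

\begin{Lem}[The Linking Lemma]\label{lem:linking}
If the twisting annuli are thin enough, there are distinct primitive classes $A,B\in H_1(\Sigma)$ with the following properties. The class $A$ contains exactly two closed orbits $o_\pm$, and $B$ contains exactly two closed orbits $o'_\pm$. These are nondegenerate, the subscripts are their fixed point indices, and
$$\lk(o_+-o_-,\ o'_+-o'_-)=\pm1 .$$
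\end{Lem}

\begin{proof}
We first find the fixed points of $g$. Since $\tau$ has none, a fixed point $p$ lies in one of the twisting annuli $N$. Then $f(p)\in N$, so $p\in N\cap\tau N$.

The set $S_j\cap\tau S_j$ consists of two small squares. In each, the band around $a_j$ crosses the band around $\tau c_j$. The first band carries two oppositely oriented strands of $d_j'$ and two strands of $d_j''$. The second carries one strand of $\tau d_j'$ and one of $\tau d_j$. So $N$ must be the annulus about $d_j'$, and each square contains two crossings of $d_j'$ with $\tau d_j'$, of opposite signs.

Each crossing gives exactly one fixed point. To see this, use coordinates $(r,s)\in[0,\sigma]\times\R/\Z$ on $N$ in which
$$f(r,s)=(r,\ s-\phi(r/\sigma)).$$
Here $\phi$ increases from $0$ to $1$, and $\phi'>0$ on $(0,1)$. Near the crossing, write $\tau(r,s')=(\tau_1,\tau_2)$. Transversality gives $\partial\tau_1/\partial s'\neq0$, so the equation $\tau_1(r,s')=r$ determines $s'$ as a function of $r$. The remaining equation for a fixed point is
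$$\phi(r/\sigma)=\tau_2(r,s'(r))-s'(r)\pmod 1 .$$
As $\sigma\to0$, the right side has bounded derivative and tends to a nonzero constant modulo $1$. For small $\sigma$ there is thus a unique solution. The trace of $Dg$ there is $-\sigma^{-1}\phi'\,\partial\tau_1/\partial s'+O(1)$. Hence the fixed point is hyperbolic, and the two crossings in a square give opposite indices.

By Lemma~\ref{lem:f}(a), the class of the orbit depends only on its square. The classes of the two squares of $S_1$ differ by $\pm u$, and those of $S_2$ differ by $\pm v$. We can therefore choose a class $A$ which occurs for $S_1$ but not for $S_2$, and a class $B$ which occurs for $S_2$ but not for $S_1$. Since $dz$ takes the value $1$ on both, they are primitive and contain no orbits of higher period.

Let $p_\pm$ be the fixed points in class $A$. Join $f(p_+)$ to $f(p_-)$ by a short arc $\lambda$ in the strand of $N$ that runs beside $c_1$. Flowing $\lambda$ for unit time sweeps out a rectangle, which lies between heights $20$ and $21$ and meets $F$ only in $\lambda$ and $\tau\lambda$. This rectangle is a homology from $o_+-o_-$ to the loop
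$$\zeta_1=\pm\big(f(\tau\lambda)-\lambda\big)$$
on the upper side of $S_1$. The arc $\tau\lambda$ crosses $a_1$ once and misses $b_1$. The arc $\lambda$ and the twisting annuli miss both curves. Thus $\zeta_1\cdot a_1=\pm1$ and $\zeta_1\cdot b_1=0$, so $\zeta_1=\pm b_1+k_1c_1$ in $H_1(S_1)$ for some $k_1$. In the same way, a rectangle between heights $50$ and $51$ is a homology from $o'_+-o'_-$ to $\zeta_2=\pm b_2+k_2c_2$. Each rectangle misses the other one and the other surface $S_j$, so the linking number we want is $\lk(\zeta_1,\zeta_2)$.

By Lemma~\ref{lem:C}(a) we may compute this in $\Sigma\times\R$. Each $c_j$ bounds a subsurface of its copy of $\Theta$, disjoint from the other graph, so it contributes nothing. The curve $b_1$ bounds the union of its band with the annulus $v\times[60,100]$. This surface meets $b_2$ algebraically once, on the copy of $u$ at height $90$. Hence $\lk(\zeta_1,\zeta_2)=\pm1$.
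\end{proof}

Every periodic orbit of $g$ visits the interior of $S_1\cup S_2$. By a small Hamiltonian perturbation of $f$ supported there, we may make all periodic points nondegenerate \cite{Robinson}. This preserves the three preceding lemmas. From now on $f$ denotes the perturbed map, and $f_n$ is formed from its translates.

\begin{Lem}\label{lem:cancel}
For every $m\geq1$ and every $E\in H_1(\Sigma)$, the indices of the fixed points of $g^m$ whose orbits have class $E$ sum to zero.
\end{Lem}

\begin{proof}
For large $q$, the maps $\tau$ and $f$ induce maps of the closed surface $F_q=F/\tau^q$. Each application of $g$ changes height by a bounded amount. So if $q$ is large compared with $m$, the fixed points of $g^m$ on $F_q$ correspond bijectively to those on $F$.

A character $\chi$ of $H_1(\Sigma)$ defines a local system on $F_q$, to which $\tau$ lifts. By Lemma~\ref{lem:f}(a), the system is trivial on each $S_j$. Thus $f$ has a lift which is the identity outside the $S_j$. By Lemma~\ref{lem:f}(b), this lift acts trivially on twisted homology. The twisted Lefschetz number of $g^m$ therefore equals that of $\tau^m$, which is zero because $\tau^m$ has no fixed points. Writing $[p]$ for the class of the orbit of length $m$ through $p$, we obtain
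$$\sum_{g^m(p)=p}\ind(g^m,p)\,\chi([p])=0 .$$
Since this holds for every $\chi$, the lemma follows.
\end{proof}

\subsection{The symplectic form on $X[n]$}\label{sec:form}

Since $H_2(P;\R)$ injects into $H_2(X;\R)$, there is a closed 2-form $\eta$ on $X$ which equals $-\kappa\wedge\xi$ on the neck. For small $\eps>0$ the form $\omega_\eps=\omega_0+\eps\eta$ is symplectic. On the neck,
$$\omega_\eps=\kappa\wedge\alpha+\beta-t\,d\kappa,\qquad \alpha=dt-\eps\xi .$$
Rescale the height in $\Sigma\times\R$ by $\eps$. Then $\alpha=\eps\,dz$, and for small $\eps$ all the $S_j$ lie in $|t|<\delta/4$. Place the disk supporting $d\kappa$ away from their projections to $\Sigma$. Near $S^1\times S_j$ the form is then $d\theta\wedge\alpha+\beta$, so we can reglue by $\mathrm{id}\times f_n$.

The result is the symplectic manifold $X[n]$, with $X[0]=X$. Its neck has been replaced by a circle bundle over part of $C_n$, which we call the \emph{wall}. The deformation class does not depend on the small number $\eps$. Regluing by a Dehn twist about $d\subset F$ is a Luttinger surgery on the Lagrangian torus $S^1\times d$ \cite{ADK}. Up to deformation, $X[n]$ is thus obtained from $(X,\omega_\eps)$ by $6n$ such surgeries on disjoint null-homologous tori.

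\begin{Prop}\label{prop:topology}
The manifold $X[n]$ is simply connected, and it is minimal if $X$ is. There is a homeomorphism $X[n]\to X$ which preserves the canonical class and the rim classes, and which takes the class of the symplectic form to $[\omega_\eps]$.
\end{Prop}

\begin{proof}
The group $\pi_1(V_2\setminus\Sigma)$ is trivial, so the circle fiber dies in $X[n]$. This fiber normally generates $\pi_1(V_1\setminus\Sigma)$. Hence $\pi_1(X[n])$ is a quotient of the group $Q$ in the proof of Lemma~\ref{lem:C}, and is trivial. Luttinger surgery preserves minimality \cite{HoLi}.

Let $U$ be the complement of a small neighborhood of the sets $S^1\times S_j$. It is common to both manifolds. The groups $H_2(S^1\times S_j)$ map to zero in both, by Lemmas~\ref{lem:f}(a) and~\ref{lem:C}(a). By duality, $H_2(U)$ surjects onto $H_2(X)$ and onto $H_2(X[n])$. Each of these is therefore the quotient of $H_2(U)$ by the radical of its intersection form. The resulting isometry preserves the stated classes, since the symplectic forms agree on $U$. Freedman's theorem \cite{Freedman} realizes it by a homeomorphism.
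\end{proof}

We use this isometry to identify the homology groups of all the $X[n]$.

\section{From orbits to tori}\label{sec:theorem}

We can now state the main result.

\begin{Thm}\label{thm:main}
Let $X$ be a minimal K\"ahler sum with $K^2>0$.
\begin{itemize}
\item[(a)] For every $n\geq0$, the only Seiberg--Witten basic classes of $X[n]$ are $\pm K$. Thus the homeomorphism $X[n]\to X$ preserves the Seiberg--Witten invariants, for suitable homology orientations.
\item[(b)] We have $\mu(X)=\infty$, and $\mu(X[n])=n$ for $n\geq1$. In particular, no two of the manifolds $X[n]$, $n\geq0$, are deformation equivalent.
\item[(c)] For $n\geq1$, the deformation class of $X[n]$ contains no K\"ahler form and no form representing $K$.
\end{itemize}
\end{Thm}

Any finite number of the $X[n]$ can be built with the same $\eps$. The homeomorphisms then also match the classes of their symplectic forms. Two consequences are worth recording before the proof.

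\begin{Cor}\label{cor:surfaces}
Let $X$ be one of the following:
\begin{itemize}
\item[(a)] a fiber sum of two or more copies of $Z_h$ and $H_h$, with $h\geq2$, other than $H_h(2)$;
\item[(b)] a minimal surface of general type with $K^2=2p_g-4$;
\item[(c)] a smooth complete intersection surface of general type.
\end{itemize}
Then there are infinitely many symplectic 4-manifolds with the homeomorphism type and Seiberg--Witten invariants of $X$, no two deformation equivalent, and none deformation equivalent to a K\"ahler surface.
\end{Cor}

\begin{proof}
We check that $X$ is diffeomorphic to a minimal K\"ahler sum with $K^2>0$.

(a) Let $V_2$ be one summand and $V_1$ the sum of the others. Both are simply connected complex surfaces with holomorphic fibrations \cite{Fuller}. A section of $V_2$ shows that the complement of a fiber is simply connected. The sum is minimal by \cite{Usher}. We have $K^2(H_h)=4-4h$ and $K^2(Z_h)=2(h-1)(h-3)$, and each fiber sum adds $8h-8$. So $K^2>0$ except for $H_h(2)$.

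(b) By Horikawa's classification \cite{Horikawa}, $X$ is diffeomorphic either to a sum in (a) with $h=2$, or to a fiber sum $Y_2(\ell)$ of $\ell\geq2$ copies of the genus two fibration $Y_2$ given by the even chain relation (see \cite{AK}). The argument for (a) applies to the latter.

(c) Degenerate a defining equation of degree $k\geq2$ to a product of equations of degrees $k-1$ and $1$. The limit is a union of two complete intersections along a curve $\Sigma$. As in \cite{MM}, $X$ is the sum of the first with a blow-up of the second at points of $\Sigma$. An exceptional curve kills the meridian of $\Sigma$ in the second summand. By adjunction, $K_\Sigma$ is the same positive multiple of the hyperplane class as $K_X$, so $\Sigma$ has genus at least two.
\end{proof}

\begin{Cor}\label{cor:dichotomy}
For each $X$ in Corollary~\ref{cor:surfaces}, at least one of the following holds. Either infinitely many pairwise nondiffeomorphic manifolds have the homeomorphism type and Seiberg--Witten invariants of $X$, or one such manifold carries infinitely many symplectic forms with the same canonical class, no two deformation equivalent.
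\end{Cor}

\begin{proof}
If the $X[n]$ fall into finitely many diffeomorphism types, one type occurs infinitely often. On that manifold, Theorem~\ref{thm:main}(a) leaves only two possible canonical classes.
\end{proof}

\subsection{Two lemmas on holomorphic curves}

Although $X[n]$ will turn out not to be K\"ahler, the Hodge index theorem still applies to the classes that concern us.

\begin{Lem}\label{lem:hodge}
Suppose $E\in H_2(X[n];\Z)$ has positive area for every form in the deformation class of $X[n]$. Then $E\in R^\perp$, and its image in $R^\perp/R$ lies in $\Lambda$.
\end{Lem}

\begin{proof}
Let $\omega^s$, $s\in\R$, be a smooth family of symplectic forms on $X$ with $\omega^0=\omega_0$. Suppose that on each compact interval of parameters they have the form \eqref{eq:neck} on a common neck about $t=0$. On such an interval, the construction of Section~\ref{sec:form} applies to the whole family once $\eps$ is small. It produces forms in the deformation class of $X[n]$. Letting $\eps\to0$ gives
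\begin{equation}\label{eq:positive}
[\omega^s]\cdot E\geq0\qquad\text{for all }s .
\end{equation}

First take $\omega^s=\omega_0+s\,d\psi\wedge\xi'$. Here $\psi(t)$ rises from $0$ to $1$ inside $(\delta/2,\delta)$, and $\xi'$ is any closed 1-form on $\Sigma$. These forms are symplectic, since $(\omega^s)^2=\omega_0^2$. The classes of the forms $d\psi\wedge\xi'$ span $R\otimes\R$. Letting $s\to\pm\infty$ in \eqref{eq:positive} shows that $E\in R^\perp$.

Now let $(E_1,E_2)$ be the corresponding pair of classes, and let $\Omega$ be a holomorphic 2-form on $V_1$. The form $\omega_1+s\operatorname{Re}\Omega$ is symplectic for every $s$, and restricts to $\beta$ on $\Sigma$. Perform the sum with $V_2$ in this family. This gives forms $\omega^s$ as above, with
$$[\omega^s]\cdot E=[\omega_0]\cdot E+s\int_{E_1}\operatorname{Re}\Omega .$$
By \eqref{eq:positive}, the integral vanishes. Since $\Omega$ was arbitrary, $E_1$ has type $(1,1)$. The same argument applies to $E_2$.
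\end{proof}

For a closed orbit $o$ in $C_n$, let $T_o=S^1\times o$ be its preimage in the wall. The class of $T_o$ is the rim class corresponding to $[o]\in H_1(\Sigma)$.

\begin{Lem}\label{lem:confine}
Fix $n$ and finitely many classes in $R$. For small $\eps$ there is a compatible $J$ on $X[n]$ such that every $J$-holomorphic curve in one of these classes, possibly disconnected and with multiplicities, is supported on tori $T_o$.
\end{Lem}

\begin{proof}
On the wall, choose a compatible $J_\eps$ which is invariant under the circle action, sends $\partial_\theta$ to the flow vector, and preserves $\ker\kappa\cap\ker\alpha$. Extend it over $X[n]$. We can make these choices converge as $\eps\to0$ outside the region $|t|<\delta/4$. By the monotonicity lemma, there is then a constant $\hbar>0$, independent of $\eps$, such that every closed curve with a point outside $|t|<\delta/2$ has area at least $\hbar$.

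A class $E\in R$ has area $\eps[\eta]\cdot E$, which is less than $\hbar$ for small $\eps$. All components of a curve in this class therefore lie in the wall. There the closed form $\beta$ is nonnegative on complex lines, and it vanishes only on the line spanned by $\partial_\theta$ and the flow.

By Lemma~\ref{lem:C}(a), the wall has the homology of its boundary component $P$, on which $\beta$ and $\omega_0$ are cohomologous. The integral of $\beta$ over the curve is thus $[\omega_0]\cdot E=0$. So each component is everywhere tangent to $\partial_\theta$ and the flow. Being compact, it is a torus $T_o$.
\end{proof}

For such a $J$, the local contribution of $T_o$ is known; see \cite[Section 2.6]{Hutchings} and \cite{IP}. Since $o$ and all its iterates are nondegenerate, $T_o$ and its unbranched covers are regular. The sign of $T_o$ is the fixed point index $\ind(o)$. Its factor in the generating function for $\Gr$ is
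\begin{equation}\label{eq:factor}
\exp\sum_{k\geq1}\frac{\ind(o^k)}{k}\,e^{k[o]} .
\end{equation}
This equals $(1-e^{[o]})^{-1}$, $1-e^{[o]}$ or $1+e^{[o]}$ according as $o$ is elliptic, positive hyperbolic or negative hyperbolic.

\subsection{Proof of Theorem~\ref{thm:main}}

(a) By Lemma~\ref{lem:confine}, the Gromov invariants of the classes in $R$ are the coefficients of the product of the factors \eqref{eq:factor}. The closed orbits in $C_n$ are $n$ copies of those in $C_1$. Lemma~\ref{lem:cancel} therefore gives
\begin{equation}\label{eq:zeta}
\sum_{E\in R}\Gr(E)\,e^E=\exp\Big(n\sum_{m\geq1}\frac1m\sum_{g^m(p)=p}\ind(g^m,p)\,e^{[p]}\Big)=1 .
\end{equation}

Now let $E$ be any class with $\Gr(E)\neq0$. The manifold $X[n]$ is minimal, so Section~\ref{sec:taubes} applies. By Lemma~\ref{lem:hodge}, both $K$ and $E$ define elements of $\Lambda$. Put $k=K\cdot E=E^2$. Since $\Gr(K-E)$ is also nonzero, $0\leq k\leq K^2$. The space $\Lambda$ has one positive direction and $K^2>0$, so
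$$k^2=(K\cdot E)^2\geq K^2E^2=K^2k .$$
Hence $k=0$ or $k=K^2$. Replacing $E$ by $K-E$ if necessary, assume $k=0$. The orthogonal complement of $K$ in $\Lambda$ is negative definite, so $E$ is zero in $\Lambda$. As $R$ is primitive, this means $E\in R$, and \eqref{eq:zeta} gives $E=0$.

Thus the only basic classes are $\pm K$. Their invariants are $\pm1$, and the relative sign depends only on the Euler characteristic and signature.

(b) Let $A',B'$ be distinct primitive classes satisfying \eqref{eq:pair}, with $L(A',B')\neq0$ in $X[n]$. By Proposition~\ref{prop:link} and Lemma~\ref{lem:hodge}, both define elements of $\Lambda$. They are isotropic and orthogonal to $K$, so as above they lie in $R$. It is therefore enough to compute $L$ on pairs of rim classes, and we do so with the $J$ of Lemma~\ref{lem:confine}. For $n=0$ there are no closed orbits, so $\mu(X)=\infty$.

For $n\geq1$, let $z_i$ be the signed sum of the orbits of class $A'$ in the $i$th slab of $C_n$. These orbits all have the same period, so Lemma~\ref{lem:cancel} shows that their signed count is zero. By Lemma~\ref{lem:C}(a), $z_i$ bounds a 2-chain in its own slab. The preimage in the wall of the sum of these chains is a 3-chain bounded by $Z_{A'}$. For an orbit $o$ of class $B'$ in the $i$th slab, this chain meets $T_o$ in $\pm\lk(z_i,o)$ times the class of the circle fiber. Hence $\ell(T_o)=|\lk(z_i,o)|$. All the slabs are alike, and so
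$$L_{X[n]}(A',B')=n\,L_{X[1]}(A',B').$$

In particular, every value of $L$ on $X[n]$ is divisible by $n$. For the classes $A,B$ of the Linking Lemma,
$$L_{X[1]}(A,B)=|\lk(o_+-o_-,\,o'_+)|-|\lk(o_+-o_-,\,o'_-)|=\pm1,$$
because the two linking numbers are consecutive integers. Thus $\mu(X[n])=n$.

(c) Since $L(A,B)\neq0$, Proposition~\ref{prop:link} shows that $A$ and $B$ are represented by holomorphic curves for every compatible almost complex structure. No form in the deformation class can represent $K$, because $K\cdot A=0$.

Suppose some form in the class were K\"ahler. Then $A$ and $B$ would be classes of effective divisors with $A^2=B^2=A\cdot B=0$. By the Hodge index theorem they would be positive multiples of each other. This is impossible for distinct primitive classes, and the proof of Theorem~\ref{thm:main} is complete.

\section{Remarks}\label{sec:remarks}

\subsection{The Horikawa problem}

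Auroux showed that the two Horikawa surfaces with $K^2=16$ differ by one Luttinger surgery \cite{Auroux}. By \cite{AAK}, that surgery does not change the symplectic manifold. Theorem~\ref{thm:main} shows that after a small deformation of the form, six other Luttinger surgeries on $H_2(6)$ do change it, while preserving its homeomorphism type and Seiberg--Witten invariants.

The deformation is essential to our argument, since the linked tori must have positive area. We therefore say nothing about symplectic manifolds with $[\omega]=K$. It would be interesting to know whether a Horikawa surface is unique among these in its homeomorphism type.

\subsection{Smooth structures}

The invariance of $L$ rests on positivity of intersections, and we have no reason to think that it is a diffeomorphism invariant. We do not know which alternative in Corollary~\ref{cor:dichotomy} holds. If $X[1]$ is diffeomorphic to $X$, then the underlying manifold of a surface of general type carries a non-K\"ahler deformation class of symplectic forms. If it is not, then $X$ has an exotic copy with the same Seiberg--Witten invariants.

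\subsection{The K3 surface}

The pencils in \cite{Fuller} generalize those of Baykur, Hayano and Monden \cite{BHM}, who were looking for an exotic symplectic Calabi--Yau surface. In the simply connected case, that is the question studied here with $X$ equal to the K3 surface. Our construction does not reach it. The graphs $\Gamma_j$ use one handle of $\Sigma$ to climb and another to link, so they need a neck of genus at least two, and a K\"ahler sum along such a neck has $b^+\geq5$.

\end{document}
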